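\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\RG}{R\Gamma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
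\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\syz}{syz}

\begin{document}

\title[Manin's conjecture for complete intersections]{Manin's conjecture for Fano complete intersections over $\FF_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture over $\FF_q(t)$, with Peyre's constant and a power saving, for every smooth complete intersection over $\FF_q$ of Fano index at least $3$, when the characteristic is large in terms of the number of variables. For a hypersurface of degree $k$ this requires $k+3$ variables. The points are counted outside a proper closed subset, and they are equidistributed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
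\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n-1}$ be a smooth complete intersection, defined by forms $f=(f_1,\dots,f_R)$ of degrees $k_1,\dots,k_R\geq2$, and let
$$
\iota=n-k_1-\dots-k_R
$$
be its Fano index. When $X$ is defined over $\FF_q$, a point of $X(\FF_q(t))$ is a morphism $\PP^1\to X$. Manin's conjecture \cite{FMT}, in the form given by Peyre \cite{Pey}, predicts for $\iota>0$ that the number of these morphisms of degree $d$ is asymptotic to an explicit multiple of $q^{\iota d}$, once an exceptional set has been removed. The purpose of this paper is to prove this for $\iota\geq3$ in large characteristic.

For hypersurfaces of degree $k$ the problem has been studied with the circle method. Lee \cite{Lee} obtained the asymptotic formula for $n>2^k(k-1)$, and Browning and Vishe \cite{BV} used such formulae to study the space of rational curves. Browning and Sawin \cite{BS} turned the method into a calculation in \'etale cohomology, still with $n$ exponential in $k$. More recently Hase-Liu \cite{HL1} has treated all smooth hypersurfaces with $n>2k(k-1)$, for large $q$. For diagonal forms, Sawin \cite{Saw} and Hase-Liu \cite{HL2} need only a number of variables that is linear in $k$, though greater than $2k$.

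The range $n\leq2k$ lies beyond the square-root barrier. There the main term $q^{(n-k)d}$ is no larger than the square root of the number of terms in the exponential sums. The barrier has a geometric meaning: for even $n$ the Fermat hypersurface contains linear spaces carrying about $q^{nd/2}$ curves of degree $d$, so that the formula predicted by the circle method is false for it. In the first critical case, the Fermat cubic in six variables, an asymptotic formula has been obtained by Browning, Glas and Wang \cite{BGW} under the Ratios Conjecture.

To state our result, let $\fp$ run over the closed points of $\PP^1_{\FF_q}$, with residue field $\FF_\fp$ of order $q_\fp$, and put
$$
\sigma_\fp=\Big(1-\frac1{q_\fp}\Big)\frac{\#X(\FF_\fp)}{q_\fp^{\dim X}},
\qquad
c_X=\frac{q^{\dim X+1}}{q-1}\prod_\fp\sigma_\fp .
$$
Thus $c_X$ is Peyre's constant. Given an open set $U\subset X$, an effective divisor $E\geq0$ on $\PP^1_{\FF_q}$ and a point $\xi\in X(E)$, let $N_U(d;\xi)$ be the number of $\FF_q$-morphisms $\PP^1\to X$ of degree $d$ which meet $U$ and restrict to $\xi$ on $E$.

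\begin{theorem}\label{t:main}
For each $n$ there are $p_0,\delta>0$ with the following property. Let $\FF_q$ have characteristic at least $p_0$, and let $X\subset\PP^{n-1}$ be a smooth complete intersection over $\FF_q$ with $\iota\geq3$. Then there is a dense open set $U_0\subset X$ such that
$$
N_U(d;\xi)=\frac{c_X}{\#X(E)}\,q^{\iota d}+O\big(q^{(\iota-\delta)d}\big)
$$
for every dense open $U\subset U_0$, every $E$ and every $\xi\in X(E)$. The implied constant is independent of $d$.
\end{theorem}

The case $E=0$ is Manin's conjecture. No genericity is assumed. The theorem applies to every smooth hypersurface of degree $k$ in $n\geq k+3$ variables, including those, like the Fermat hypersurface, on which the complement of $U_0$ may carry far more points than $U_0$ does. Since $c_X>0$, letting $E$ vary gives the following.

\begin{cor}
Under the hypotheses of Theorem~\ref{t:main}, the variety $X$ satisfies weak approximation over $\FF_q(t)$. In particular $X(\FF_q(t))$ is Zariski dense.
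\end{cor}

As in \cite{BS}, we work with polynomial solutions having a fixed leading coefficient, and the main step is a statement about their cohomology. Let $K$ be an algebraically closed field, let $Y\subset\AA^n$ be the cone $f=0$, and put $Y^\circ=Y-\{0\}$. For $v\in Y^\circ(K)$ let
$$
Z_d=\{g\in K[t]^n:\ f(g)=0,\ \deg(g-vt^d)<d\}.
$$
The coordinates of $g$ are allowed to have common roots, which we call \emph{base points}. For a monic polynomial $B$, let $J_B$ be the scheme of solutions of $f\equiv0\bmod B$, let $J_B^\circ$ be the open set of solutions that vanish at no root of $B$, and let $\ev:Z_d\to J_B$ be reduction modulo $B$.

\begin{theorem}\label{t:coh}
For each $n$ there are $p_0,A>0$ with the following property. Let $K$ have characteristic $0$ or at least $p_0$, and let $X\subset\PP^{n-1}_K$ be a smooth complete intersection with $\iota\geq3$. There is a dense open set $U_0\subset X$ such that, if $v$ lies over $U_0$, then
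$$
H^i(J_B^\circ,G)\longrightarrow H^i(\ev^{-1}J_B^\circ,\ev^*G)
$$
is an isomorphism for every monic $B$, every constructible $\Ql$-sheaf $G$ on $J_B^\circ$, and all $i\geq0$ with $d\geq A(\deg B+i+1)$.
\end{theorem}

In particular, every fibre of $\ev$ over $J_B^\circ$ has the cohomology of a point in a range of degrees that grows linearly with $d$.

Exponential sums play no part in the proof. We use instead the fact that $Z_d$ is a cone under rescaling of $t$, as is familiar for flag varieties from work of Finkelberg and Mirkovi\'c \cite{FM}. Every point of this cone passes through $v$, so curves inside accumulating subvarieties do not appear, even in the limit. The difficulty lies in the singularities of $Z_d$ at solutions with base points. These are described by the local models of Grinberg--Kazhdan \cite{GK} and Drinfeld \cite{Dri} (see also \cite{BNS}), which are not smooth over the jet schemes of $Y$. The main new observation is that the two have the same local cohomology after integration along a stratum, as a consequence of Braden's theorem on hyperbolic localisation \cite{Bra}. This leads to an induction in which each base point gains $\iota$ cohomological degrees.

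We also need to know that few curves meeting $U_0$ fail to be very free. In characteristic zero such questions have been related to the Fujita invariant by Lehmann, Riedl and Tanimoto \cite{LRT}, and \S\ref{s:zero} follows their philosophy. We pass to a fixed positive characteristic by degenerating a curve of large degree to a tuple of curves of bounded degree. Base points are finally removed by a cohomological inclusion--exclusion, in the spirit of the homological sieve of Das, Lehmann, Tanimoto and Tosteson \cite{DLTT}.

The result has some limitations. We do not compute $p_0$ or $U_0$. Unlike \cite{Lee,HL1}, we need the coefficients of $f$ to be constant. The hypothesis $\iota\geq3$ is essential to the method, since for $\iota\leq2$ the multiple covers of lines or conics violate Proposition~\ref{p:free} below.

\section{Overview of the argument}\label{s:overview}

We assume throughout that $\iota\geq3$, and write
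$$
\kappa=k_1+\dots+k_R,\qquad \nu=n-R=\dim Y .
$$
Thus $\nu-(\kappa-R)=\iota$ and $\dim X\geq3$. Named constants depend only on $n$. Complexes lie in $D^b_c(-,\Ql)$, with $\ell$ invertible in the ground field, and all functors are derived. We call a map of complexes \emph{$\rho$-connected} if its cone lies in $D^{\geq\rho}$. Besides the usual formalism of \'etale cohomology and Deligne's theory of weights \cite{Del}, we use the following facts.

\begin{itemize}
\item[(T1)] \emph{Perverse amplitude} \cite[\S\S4.1--4.2]{BBD}. The condition $G\in\pD^{\geq a}$ is preserved by $i^!$ and $i_*$ for a locally closed immersion $i$. Smooth pullback of relative dimension $c$ replaces $a$ by $a+c$. Restriction to a subscheme locally defined by $c$ equations replaces $a$ by $a-c$. The bounds add under external products. If $G\in\pD^{\geq a}$ has support of dimension at most $b$, then $\RG(G)\in D^{\geq a-b}$. The dual statements also hold.

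\item[(T2)] \emph{K\"unneth formula} \cite[4.2.7]{BBD}. The functor $i^!$ commutes with external products, and also with smooth pullback.

\item[(T3)] \emph{Hyperbolic localisation} \cite[Theorem 1 and \S3]{Bra}. If a torus acts on $V$ by a map $\mu$, a complex $G$ is \emph{weakly equivariant} if $\mu^*G\cong L\boxtimes G$ for a rank one local system $L$ on the torus. This is preserved by duality and by direct and inverse images under equivariant maps. Let $V$ be an invariant locally closed subset of a linear representation of $\Gm$, with fixed locus $V^0$. Let $i^\pm:V^\pm\to V$ be the set of points with a limit in $V$ as $\lambda^{\pm1}\to0$, and let $\pi^\pm:V^\pm\to V^0$ be the limit. For weakly equivariant $G$ we have
$$
\pi^-_*(i^-)^!G\cong\pi^+_!(i^+)^*G .
$$
If $V=V^+$ or $V=V^-$, then $\RG(V,G)\to\RG(V^0,G)$ is an isomorphism. We refer to the last statement as \emph{contraction}.
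\end{itemize}

A \emph{solution} is a vector $g\in K[t]^n$ with $f(g)=0$. It is \emph{primitive} if it has no base points. A primitive solution of degree $d$ defines a morphism $\PP^1\to X$ of degree $d$. The Jacobian matrix $\partial f$ defines a vector bundle $\hT$ of rank $\nu$ on $X$, by
\begin{equation}\label{eq:T}
0\to\hT\to\cO(1)^n\to\bigoplus_{i}\cO(k_i)\to0 .
\end{equation}
We have $g^*\hT=\bigoplus\cO(a_i)$ with $a_i\leq d$ and $\sum a_i=\iota d$. We say that $g$ is \emph{$\mu$-free} if every $a_i\geq\mu$. The following estimate takes the place of a minor arc bound. It is proved in \S\S\ref{s:zero}--\ref{s:large}.

\begin{prop}\label{p:free}
There are constants $p_0$, $C$ and $0<\delta_0\leq1$ such that the following holds if $K$ has characteristic $0$ or at least $p_0$. There is a dense open set $U_0\subset X$ such that, for all $d,\mu\geq0$, the primitive solutions of degree $d$ which meet $U_0$ and are not $\mu$-free form a set of dimension at most
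$$
(\iota-\delta_0)d+\mu+C .
$$
\end{prop}

This is the set $U_0$ of both theorems. If $X$ is defined over $\FF_q$ we shrink $U_0$ so that it is too. Until the end of \S\ref{s:series} we assume the hypothesis on the characteristic, and that $v$ lies over $U_0$.

Each $g\in Z_d$ is uniquely of the form $\Gamma g'$, where $\Gamma$ is monic of some degree $\gamma$ and $g'\in Z_{d-\gamma}$ is primitive. We say that $g$ is \emph{$s$-regular} if $\gamma<s$ and $g'$ is $3ns$-free.

\begin{lemma}\label{l:regular}
There is a constant $A_0\geq1$ such that, if $s\geq0$ and $d\geq A_0(s+1)$, the points of $Z_d$ that are not $s$-regular form a set of dimension at most $\iota d-2s$. In particular $\dim Z_d\leq\iota d$ for $d\geq A_0$.
\end{lemma}

\begin{proof}
At a primitive $0$-free point, $Z_{d-\gamma}$ is smooth of dimension $\iota(d-\gamma)$. So the points with $\gamma\geq s$ and $g'$ $3ns$-free have dimension at most $\gamma+\iota(d-\gamma)\leq\iota d-2s$. By Proposition~\ref{p:free}, those with $g'$ not $3ns$-free have dimension at most $(\iota-\delta_0)d+3ns+C$, which suffices if $A_0$ is large. For the last statement take $s=0$.
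\end{proof}

Theorem~\ref{t:coh} is proved in \S\S\ref{s:local}--\ref{s:jets}. In \S\ref{s:series} we deduce from it an asymptotic formula in residue classes to large moduli.

\begin{prop}\label{p:count}
There are constants $q_0,\ve,\delta_1>0$ such that the following holds if $X$ is defined over $\FF_q$ with $q\geq q_0$. Let $B$ be an effective divisor on $\PP^1_{\FF_q}$ of degree $m\leq\ve d$. Let $j\in H^0(B,\cO(d))^n$ be a nowhere vanishing solution of $f=0$, which lies over $U_0$ at some geometric point of multiplicity one in $B$. Then the number of nowhere vanishing $g\in H^0(\PP^1,\cO(d))^n$ with $f(g)=0$ and $g|_B=j$ is
$$
q^{\iota d+\nu(1-m)}\Big(\prod_{\fp\notin B}\sigma_\fp+O_n(q^{-\delta_1d})\Big).
$$
\end{prop}

By Deligne's theorem and the inequality $\dim X\geq3$, we have
\begin{equation}\label{eq:sigma}
\sigma_\fp=1+O_n(q_\fp^{-3/2}).
\end{equation}
So for large $q$ every partial product of the $\sigma_\fp$ lies between $1/2$ and $2$.

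\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume that $p_0\geq q_0$, and that $d$ is so large that $r=\lfloor\ve d/2\rfloor$ exceeds $\deg E$. For a closed point $\fp$ of degree $r$, let $N_\fp$ be the number of morphisms $\varphi$ of degree $d$ with $\varphi|_E=\xi$ and $\varphi(\fp)\in U$. We apply Proposition~\ref{p:count} with $B=E+\fp$, sum over the $\#\cO(E)^\times\cdot(q^r-1)\#U(\FF_\fp)$ relevant classes $j$, and divide by $q-1$. Here $\cO(E)$ denotes the ring of functions on $E$. Since $X$ is smooth,
$$
\#\cO(E)^\times\,\#X(E)=q^{\nu\deg E}\prod_{\fp'\in E}\sigma_{\fp'},
\qquad
(q^r-1)\#U(\FF_\fp)=q^{\nu r}\sigma_\fp\big(1+O(q^{-r})\big).
$$
It follows that, uniformly in $\fp$,
$$
N_\fp=\frac{c_X}{\#X(E)}\,q^{\iota d}\big(1+O(q^{-r}+q^{-\delta_1d})\big).
$$
A morphism counted by $N_U(d;\xi)$ sends only $O(d)$ points outside $U$. It is therefore counted by $N_\fp$ for all but $O(d)$ of the $\gg q^r/r$ points $\fp$ of degree $r$. Hence the average of $N_\fp$ is $N_U(d;\xi)(1+O(d^2q^{-r}))$, and the theorem follows.
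\end{proof}

\section{Local models at a base point}\label{s:local}

Write $J_m=J_{t^m}$. For an open cone $U\subset Y^\circ$, let $J_m(U)\subset J_m$ be the smooth open set where $g(0)\in U$. The \emph{depth} of a jet or of a solution is its order of vanishing at $t=0$.

\begin{lemma}\label{l:jets}
For $0\leq\gamma\leq m$, the jets of depth at least $\gamma$ in $J_m$ form a set of dimension at most $\nu m-\iota\gamma$.
\end{lemma}

\begin{proof}
We use induction on $m$. For $\gamma\geq1$, division by $t^\gamma$ identifies this set with the cone of $g'\bmod t^{m-\gamma}$ such that $t^{k_i\gamma}f_i(g')\equiv0\bmod t^m$. Inside this cone, $J_{m-\gamma}$ is cut out by at most $(\kappa-R)\gamma$ homogeneous equations. So its dimension is at most $\nu(m-\gamma)+(\kappa-R)\gamma=\nu m-\iota\gamma$. The case $\gamma=0$ follows, since $\dim J_m(Y^\circ)=\nu m$.
\end{proof}

We shall need to let the modulus vary. Let $S$ be either the affine line with coordinate $z$, or the point $z=0$. Let $B\in K[z,t]$ be homogeneous of degree $m\geq0$ and monic of degree $m$ in $t$. Let $\cJ_B$ be the scheme of pairs $(z,g\bmod B)$ with $z\in S$ and $f(g)\equiv0\bmod B$. Its fibre over $z=0$ is $J_m$. The torus $T=\Gm^2$ acts on it by
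$$
(\lambda,u)\cdot(z,g)=(\lambda z,\ u\,g(t/\lambda)).
$$

The following construction is a variant of Drinfeld's \cite{Dri}. Split the coordinates on $\AA^n$ as $(x,y)\in\AA^\nu\times\AA^R$. Let $M=\partial f/\partial y$ and $\Delta=\det M$, a form of degree $\kappa-R$. For $e\geq0$ let $\cN=\cN_{B,e}$ be the scheme whose points over a $K$-algebra $A$ consist of $z\in S(A)$, a monic $W\in A[t]$ of degree $e$, and
$$
g=(x\bmod BW^3,\ y\bmod BW^2),
$$
subject to two conditions:
\begin{enumerate}
\item $W$ divides $\Delta(g)$, and the quotient is invertible modulo $W$;
\item $f(g)\in BW^2\Lambda$, where $\Lambda=M(g)A[t]^R+WA[t]^R$.
\end{enumerate}
Condition (2) does not depend on the representative of $g$, because adding $BW^2\eta$ to $y$ adds $BW^2M(g)\eta$ to $f(g)$ modulo $BW^3$. For $e=0$ we have $\cN=\cJ_B$.

Under (1), the $A$-module $A[t]^R/\Lambda$ is locally free of rank $e$. Indeed, for $e\geq1$ the matrix $M(g)$ is injective over each residue field of $A$, so its cokernel is flat, and $A[t]^R/\Lambda$ is the direct summand of this cokernel supported on $W=0$.

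Let $p:\cN\to\cJ_B$ be the reduction map. We obtain $\cN$ from an affine space bundle of rank $e+3e\nu+2eR$ over $\cJ_B$ by imposing $e$ equations and an open condition for (1), and then $(2R+1)e$ equations for (2). By (T1),
\begin{equation}\label{eq:level}
G\in\pD^{\geq\nu m}(\cJ_B)\quad\Longrightarrow\quad p^*G\in\pD^{\geq\nu(m+3e)-e}(\cN).
\end{equation}

Translating in $t$ gives models at any point $\tau\in K$, with modulus a power of $t-\tau$. Together they describe $Z_d$ near its regular points.

\begin{lemma}\label{l:smooth}
Let $g=\Gamma g'\in Z_d$ be $s$-regular, and let $\tau_1=0,\tau_2,\dots,\tau_r$ be distinct points that include the roots of $\Gamma$. Let $B_1=B$ be as above, let $B_i$ be a power of $t-\tau_i$ (possibly $1$) for $i\geq2$, and suppose that $\sum\deg B_i\leq s$. For each $i$ choose a splitting of the coordinates with $\Delta_i(g'(\tau_i))\neq0$. Let $\cN_i$ be the corresponding model with modulus $B_i$ and $e_i=(\kappa-R)\ord_{\tau_i}\Gamma$, where only $\cN_1$ involves $S$. Then reduction defines a smooth map from an \'etale neighbourhood of $(0,g)$ in $S\times Z_d$ to $\prod\cN_i$.
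\end{lemma}

\begin{proof}
The polynomial $\Delta_i(g)$ vanishes to order exactly $e_i$ at $\tau_i$. By Hensel's lemma, the factor $(t-\tau_i)^{e_i}$ extends uniquely to a monic factor $W_i$ on an \'etale neighbourhood. This defines the map. The polynomials $B_iW_i^3$ are pairwise coprime near our point. Their total degree $\mu$ is at most $3ns$, and $3ns\leq d$ because $g'$ is $3ns$-free.

Let $P$ be the scheme of points of $\prod\cN_i$ together with a polynomial vector $vt^d+\cdots$ reducing to them. Near our point it is an affine space bundle over $\prod\cN_i$. On $P$, the vector $f(g)$ is a section of the vector bundle
$$
\{b\in A[t]^R:\ \deg b_j<k_jd\text{ for all $j$},\quad b\in B_iW_i^2\Lambda_i\text{ for all $i$}\},
$$
and its zero locus is our \'etale neighbourhood. It suffices to show that its derivative along the fibre of $P$ is surjective at the given point.

This derivative is obtained by taking global sections of a map $h\mapsto\partial f(g)h$ of vector bundles on $\PP^1$. The source is the subsheaf of $\cO(d-1)^n$ on which, for each $i$, the $x$-part is divisible by $B_iW_i^3$ and the $y$-part by $B_iW_i^2$. The target is the subsheaf of $\bigoplus\cO(k_jd-1)$ defined by the modules $B_iW_i^2\Lambda_i$. The map is surjective at $\tau_i$, where $\Lambda_i$ is generated by the columns of $M_i(g)$. It is surjective elsewhere, including at $\infty$, since $Y^\circ$ is smooth. Its kernel contains $g'^*\hT(\deg\Gamma-1-\mu)$ as a subsheaf of full rank, and so has no $H^1$. Hence it is surjective on global sections.
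\end{proof}

For the rest of the section fix $\gamma\geq1$, put $e=(\kappa-R)\gamma$, and let $U\subset Y^\circ$ be an open cone on which $\Delta\neq0$. Consider the stratum
$$
\cN^-=\{z=0,\ W=t^e,\ g=t^\gamma g'\text{ with }g'(0)\in U\}\subset\cN .
$$
On it $\Lambda=\bigoplus_i t^{(k_i-1)\gamma}A[t]$. So condition (2) reads $f(g')\equiv0\bmod t^{m+2e-\gamma}$, which is the precision to which the $y$-part of $g'$ is given. Since $x$ is an \'etale coordinate on $U$, we obtain
\begin{equation}\label{eq:minus}
\cN^-\cong J_{m'}(U),\qquad m'=m+3e-\gamma .
\end{equation}
For a complex $G$ on $\cJ_B$, let $G^-$ be the complex $i^!p^*G$ on $J_{m'}(U)$, where $i$ is the inclusion of $\cN^-$. As $\nu\gamma-e=\iota\gamma$, it follows from \eqref{eq:level} that
\begin{equation}\label{eq:gain}
G\in\pD^{\geq\nu m}\quad\Longrightarrow\quad G^-\in\pD^{\geq\nu m'+\iota\gamma}.
\end{equation}
This gain of $\iota\gamma$ is what drives the argument.

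\begin{lemma}\label{l:inflate}
Let $l\geq0$, and let $\widetilde G$ be the pullback of $G$ to $\cJ_{t^lB}$. Then $\widetilde G^-$ is the pullback of $G^-$ under $J_{m'+l}(U)\to J_{m'}(U)$.
\end{lemma}

\begin{proof}
By (T2) it suffices to show that $\cN_{t^lB,e}\to\cN_{B,e}$ is smooth at points with $W=t^e$. The source is the zero locus, in an affine space bundle over the target, of the class of $f(g)/BW^2$ in $\Lambda/t^l\Lambda$. The derivative in the $y$-direction is $M(g)$. It is surjective because its columns generate $\Lambda$ near $t=0$.
\end{proof}

We call a complex on $\cJ_B$ or on $J_m(U)$ \emph{monodromic} if it is weakly $T$-equivariant. When $S$ is a point we also allow it to become so after pullback by $g\mapsto\theta g$, for some $\theta\in K[t]$ with $\theta(0)\neq0$.

\begin{lemma}\label{l:braden}
If $G$ is monodromic, then so is $G^-$. Suppose moreover that $m>\kappa\gamma$, and let
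$$
\cJ^-=\{z=0,\ g=t^\gamma g'\text{ with }g'(0)\in U\}\subset\cJ_B .
$$
Then pullback along $p$ gives an isomorphism
$$
\RG(\cJ^-,i^!G)\longrightarrow\RG(\cN^-,G^-).
$$
\end{lemma}

\begin{proof}
When $S$ is a point, multiplication by $\theta$ is an automorphism of $\cJ_B$ and of the open part of $\cN$ where $W$ is prime to $\theta$. It commutes with $p$ and preserves both strata. So we may assume that $G$ is weakly $T$-equivariant. The action of $T$ lifts to $\cN$, with $W\mapsto\lambda^eW(t/\lambda)$, and \eqref{eq:minus} is equivariant up to an automorphism of $T$. This proves the first statement.

Now let $m>\kappa\gamma$. Over $\cJ^-$ the polynomial $\Delta(g)$ has order exactly $e$ at $0$, so either $W=t^e$ or $W(0)\neq0$. Hence $\cN^-$ is open and closed in $p^{-1}(\cJ^-)$, and the map in the statement is defined.

Let $\Gm$ act through $\lambda\mapsto(\lambda,\lambda^\gamma)$. We use as coordinates $z$, the coefficients of $W$, and the coefficients $g_i$ of the reduced representative of $g$. The first two have positive weights, and $g_i$ has weight $\gamma-i$. Choose an open set of $\AA^n$ on which $\Delta\neq0$ and which meets $Y$ in $U$, and restrict to the open parts of $\cJ_B$ and $\cN$ where $g_\gamma$ lies in it. Both fixed loci are then $\{t^\gamma g_\gamma: g_\gamma\in U\}$, and the repelling sets are $\cJ^-$ and $\cN^-$.

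The attracting sets coincide. On either of them $g$ is a polynomial of degree $\gamma$, and since $m>\kappa\gamma$ the congruence $f(g)\equiv0\bmod B$ forces $f(g)=0$. Moreover $\Delta(g)$ has degree exactly $e$, so that $W=\Delta(g)/\Delta(g_\gamma)$ is determined. Thus $p:\cN^+\to\cJ^+$ is an isomorphism. Applying (T3) on both spaces, we find that the source and target of our map are abstractly isomorphic, for every weakly equivariant $G$.

Let $j$ be the inclusion of the complement of $\cJ^-$, and consider the triangle
$$
i_*i^!G\to G\to j_*j^*G .
$$
For the third term the source of our map is zero, and hence so is the target. For the first term the map is $\RG(\cJ^-,i^!G)\to\RG(\cN^-,p^*i^!G)$. By contraction both sides restrict isomorphically to the common fixed locus. So the map is an isomorphism for $G$.
\end{proof}

\section{Equidistribution of jets}\label{s:jets}

We first prove Theorem~\ref{t:coh} for a class of coefficients that is preserved by the operation $G\mapsto G^-$.

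\begin{definition}
A \emph{local test} of length $m\geq1$ at $0$ is a pair $(\Omega,G)$, where $G\in\pD^{\geq\nu m}(\Omega)$ is monodromic and $\Omega$ is either $J_m$ or $J_m(U)$ for an open cone $U\subset Y^\circ$. We call it \emph{closed} in the first case and \emph{open} in the second. Local tests at other points are defined by translation. A \emph{test} of length $m$ is a collection of local tests $(\Omega_i,G_i)$ at distinct points $\tau_i$, whose lengths $m_i$ sum to $m$. We put $B=\prod(t-\tau_i)^{m_i}$, $\Omega=\prod\Omega_i\subset J_B$ and $G=\boxtimes_i G_i$.
\end{definition}

If $m\leq d$, then $Z_d$ is cut out by $\kappa d-Rm$ equations in an affine space bundle of rank $n(d-m)$ over $J_B$. Hence
\begin{equation}\label{eq:global}
G\in\pD^{\geq\nu m}\quad\Longrightarrow\quad\ev^*G\in\pD^{\geq\iota d}.
\end{equation}
The same holds for the map $S\times Z_d\to\cJ_B$.

\begin{prop}\label{p:test}
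Let $\rho\geq-1$, let $(\Omega,G)$ be a test of length $m$, and suppose that
\begin{equation}\label{eq:range}
d\geq A_0m+4nA_0(\rho+2).
\end{equation}
Then $\RG(\Omega,G)\to\RG(\ev^{-1}\Omega,\ev^*G)$ is $\rho$-connected.
\end{prop}

The proof is by induction on $\rho$. By (T1), \eqref{eq:global} and Lemmas~\ref{l:regular} and~\ref{l:jets}, both complexes lie in $D^{\geq0}$, which settles the case $\rho=-1$. We now fix $\rho\geq0$, assume the proposition for all smaller values, and assume \eqref{eq:range}.

We shall extend the test across a closed set $\Sigma$ in one of two ways. In each case we obtain a modulus $B_0$ as in \S\ref{s:local}, a monodromic complex $G_0\in\pD^{\geq\nu\deg B_0}(\cJ_{B_0})$ whose $!$-restriction to $\Sigma$ is zero, and a remaining test $(\Omega',G')$ away from $0$.

\begin{itemize}
\item[(I)] Suppose that all the local tests are closed. Let $S=\AA^1$, $B_0=\prod(t-z\tau_i)^{m_i}$ and $\Sigma=\{z=0\}$. The map $(\lambda,g)\mapsto(\lambda,\lambda^dg(t/\lambda))$ identifies $\Gm\times J_B$ with $\cJ_{B_0}-\Sigma$. Let $G_0$ be the direct image of $\Ql\boxtimes G$. It is weakly $T$-equivariant, because $G$ is weakly equivariant under scalars. Let $\Omega'$ be a point.

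\item[(II)] Suppose that the first local test is open, and translate so that $\tau_1=0$. Let $S$ be a point, $B_0=t^{m_1}$ and $\Sigma=J_{m_1}-\Omega_1$. Let $G_0$ be the direct image of $G_1$, and let $(\Omega',G')$ consist of the other local tests.
\end{itemize}

Put $l=n(\rho+1)$ and $\cJ=\cJ_{t^lB_0}$. Let $\widetilde G_0$ and $\widetilde\Sigma$ be the pullbacks of $G_0$ and $\Sigma$ to $\cJ$. Put $H=\widetilde G_0\boxtimes G'$, and let $V\subset S\times Z_d$ be the inverse image of $\cJ\times\Omega'$.

\begin{lemma}\label{l:boundary}
In both cases, the map on cohomology with supports
$$
\RG_{\widetilde\Sigma\times\Omega'}(\cJ\times\Omega',H)\longrightarrow
\RG_{\ev^{-1}(\widetilde\Sigma\times\Omega')}(V,\ev^*H)
$$
is $(\rho+1)$-connected.
\end{lemma}

\begin{proof}
Put $s=m+n(\rho+2)$. Then $m+l\leq s$ and $d\geq A_0(s+1)$, so Lemmas~\ref{l:regular} and~\ref{l:smooth} apply. We also have $\ev^*H\in\pD^{\geq\iota d}$. The set $\widetilde\Sigma$ lies over $z=0$ and contains all jets of positive depth. We filter it by depth. It suffices to prove that the map
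\begin{equation}\label{eq:piece}
\RG(Q\times\Omega',i^!H)\longrightarrow\RG(\ev^{-1}(Q\times\Omega'),i^!\ev^*H)
\end{equation}
is $(\rho+1)$-connected for each piece $Q$.

\emph{Depth zero.} Here $\cJ\to\cJ_{B_0}$ is smooth, so $i^!H=0$. By Lemma~\ref{l:smooth} and (T2), the complex $i^!\ev^*H$ vanishes at $s$-regular points. Hence the target of \eqref{eq:piece} lies in $D^{\geq2s}$.

\emph{Depth at least $\gamma=\rho+2$.} We have $\widetilde G_0\in\pD^{\geq\nu(l+\deg B_0)}$, so the source lies in $D^{\geq\iota\gamma}$ by Lemma~\ref{l:jets}. The solutions of depth at least $\gamma$ form a copy of $Z_{d-\gamma}$, of dimension at most $\iota(d-\gamma)$. So the target also lies in $D^{\geq\iota\gamma}$.

\emph{Depth $\gamma$ with $1\leq\gamma\leq\rho+1$.} The cones $\{\Delta\neq0\}$, for the various splittings of the coordinates, cover $Y^\circ$. By Mayer--Vietoris we may replace $Q$ by the stratum $\cJ^-$ attached to an intersection $U$ of these cones. Write $L=\ev^{-1}(\cJ^-\times\Omega')$. The substitution $g=t^\gamma g'$ identifies $L$ with an open subset of $Z_{d-\gamma}$. Choosing the factor $W$ gives an \'etale neighbourhood of $L$ in $V$ on which $\ev$ factors through $\cN_{t^lB_0,e}\times\Omega'$. So \eqref{eq:piece} is the composite
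\begin{align*}
\RG(\cJ^-\times\Omega',i^!H)
&\xrightarrow{\ \alpha\ }\RG(\cN^-\times\Omega',\widetilde G_0^-\boxtimes G')\\
&\xrightarrow{\ \beta\ }\RG(L,h^*(\widetilde G_0^-\boxtimes G'))
\xrightarrow{\ \psi\ }\RG(L,i^!\ev^*H),
\end{align*}
where $h:L\to\cN^-\times\Omega'$ is reduction and $\psi$ comes from base change.

Since $l>\kappa\gamma$, the map $\alpha$ is an isomorphism by Lemma~\ref{l:braden}.

By Lemma~\ref{l:inflate}, and since truncation of jets on $U$ is a tower of affine space bundles, we may replace $\widetilde G_0^-$ by $G_0^-$ in $\beta$. By \eqref{eq:gain} and Lemma~\ref{l:braden}, the complex $G_0^-[\iota\gamma]$ defines an open local test at $0$. Viewed in terms of $g'$, the pair $(\Omega',G')$ is still a test, because $t^\gamma$ is a unit at the other points. So $\beta[\iota\gamma]$ is the map of Proposition~\ref{p:test} for $Z_{d-\gamma}$ and a test of length at most $m+3n\gamma$. By \eqref{eq:range},
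$$
d-\gamma\geq A_0(m+3n\gamma)+4nA_0(\rho-\gamma+2).
$$
The inductive hypothesis applies with $\rho-\gamma$ in place of $\rho$. Hence $\beta$ is $(\rho-\gamma+\iota\gamma)$-connected.

Finally, $\psi$ is induced by a map between objects of $\pD^{\geq\iota d}(L)$. By Lemma~\ref{l:smooth} and (T2), this map is an isomorphism at $s$-regular points. So $\psi$ is $(2s-1)$-connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:test}]
We use a further induction on the number of open local tests. If there are none we are in case (I), and $V=\AA^1\times Z_d$. The action $(z,g)\mapsto(\lambda z,\lambda^dg(t/\lambda))$ contracts $V$ to $(0,vt^d)$. Since $m+l\leq d$, it contracts $\cJ$ to the image of this point. So $\RG(\cJ,H)\to\RG(V,\ev^*H)$ is an isomorphism. By Lemma~\ref{l:boundary}, the corresponding map over $z\neq0$ is $\rho$-connected. That map is the tensor product of $\RG(\Gm,\Ql)$ with
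$$
\RG(J_{t^lB},G)\longrightarrow\RG(Z_d,\ev^*G),
$$
and $\RG(J_{t^lB},G)=\RG(J_B,G)$ by contraction under scalars. This proves the claim.

Otherwise we are in case (II). By contraction under scalars again, the map $\RG(\cJ\times\Omega',H)\to\RG(V,\ev^*H)$ is the one attached to the test in which $(\Omega_1,G_1)$ is replaced by the closed local test $(J_{m_1},G_0)$. It is therefore $\rho$-connected. By Lemma~\ref{l:boundary}, so is the corresponding map on the complement of $\widetilde\Sigma$. Since $\cJ-\widetilde\Sigma$ is a tower of affine space bundles over $\Omega_1$, this is the required map.
\end{proof}

To remove the monodromy condition we use an elementary case of the Mellin transform of Gabber and Loeser \cite{GL}.

\begin{lemma}\label{l:mellin}
Let $\cE$ be a complex on $\Gm^N$. If $\RG_c(\Gm^N,\cE\otimes L)\in D^{\leq a}$ for every external product $L$ of tame rank one local systems, then $\cE\in D^{\leq a}$.
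\end{lemma}

\begin{proof}
By proper base change and induction, we may take $N=1$. A perverse sheaf $P$ on $\Gm$ has compactly supported cohomology only in degrees $0$ and $1$. So the spectral sequence for the perverse truncations of $\cE\otimes L$ degenerates, and it suffices to find, for $P\neq0$, an $L$ with $\RG_c(P\otimes L)\neq0$. If $P$ has non-zero Euler characteristic, take $L$ trivial. Otherwise $P$ is a shifted tame local system, by the Grothendieck--Ogg--Shafarevich formula, and we take $L$ dual to a rank one quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coh}]
Write $m=\deg B$ and $J=J_B^\circ$. Put
$$
c=(\nu+4)m,\qquad\rho=i+c+2\nu m+2,\qquad s=\rho+m .
$$
Choose $A$ so that the hypothesis implies \eqref{eq:range}, and hence $d\geq A_0(s+1)$. Let $O\subset\ev^{-1}J$ be the complement of the closure of the points that are not $s$-regular, and let $h:O\to J$ be the restriction of $\ev$. For $G\in\pD^{\geq-4m}(J)$, it follows from \eqref{eq:global} and Lemma~\ref{l:regular} that $\RG(\ev^{-1}J,\ev^*G)\to\RG(O,h^*G)$ is $(\rho-c)$-connected. So we may work on $O$.

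Let $\cE$ be the cone of $h_!h^!\Ql\to\Ql$. By Lemma~\ref{l:smooth}, the map $h$ is \'etale locally a smooth map followed by a projection $J\times\cN'\to J$. Hence $h^!P=h^!\Ql\otimes h^*P$ for every complex $P$ on $J$. If $P$ is the Verdier dual of $G$, then the dual of
\begin{equation}\label{eq:onO}
\RG(J,G)\longrightarrow\RG(O,h^*G)
\end{equation}
has cone $\RG_c(J,\cE\otimes P)$, by the projection formula.

Let $B$ have $r$ distinct roots, so that $T^r$ acts on $J$. Given a point of $J$, let $\pi:T^r\to J$ be its orbit map, and take $P=\pi_!L$ with $L$ as in Lemma~\ref{l:mellin}. Then $P\in\pD^{\leq4r}$, and its dual $G$ is an external product of monodromic complexes. So $G[-c]$ is a test, and \eqref{eq:onO} is $(\rho-c)$-connected by Proposition~\ref{p:test}. Thus $\RG_c(T^r,\pi^*\cE\otimes L)\in D^{\leq c-\rho}$. Lemma~\ref{l:mellin} now gives $\cE\in D^{\leq c-\rho}$.

Finally let $G$ be any constructible sheaf. Its dual $P$ lies in $D^{\leq0}$, so $\RG_c(J,\cE\otimes P)$ lies in degrees at most $c-\rho+2\nu m=-i-2$. Hence \eqref{eq:onO} is $(i+1)$-connected.
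\end{proof}

\section{The singular series}\label{s:series}

In this section we prove Proposition~\ref{p:count}. Let $F$ be the $\FF_q$-scheme of $g\in H^0(\PP^1,\cO(d))^n$ with $f(g)=0$ and $g|_B=j$, and let $F^\circ\subset F$ be the open set where $g$ has no base point. Put
$$
D=\iota d+\nu(1-m),\qquad \mathcal C=\PP^1-B .
$$
Cohomology is taken over $\overline\FF_q$. There we may move the distinguished point of $B$ to $\infty$, and $F$ becomes a fibre of $Z_d\to J_{B'}$ over a point of $J_{B'}^\circ$, with $\deg B'=m-1$. Let $s=\lfloor d/A'\rfloor$, where $A'$ is a large constant, and take $\ve$ small in terms of $A'$. Then
$$
s\geq2(\nu m+1),\qquad d\geq A_0(s+1),\qquad d\geq A(m+5s+2).
$$
We call a complex of Frobenius modules \emph{negligible} if it lies in $D^{\leq w}$, where
$$
w=2D+\nu m-s .
$$

Theorem~\ref{t:coh} concerns ordinary cohomology, so we work with its dual. Let $\cK=\omega_F[-2D](-D)$, where $\omega_F$ is the dualising complex. The scheme $F$ is cut out in an affine space by $D$ fewer equations than variables, so $\cK\in\pD^{\leq D}$. At the $s$-regular points of $F^\circ$ it is smooth of dimension $D$, and $\cK=\Ql$. By Lemma~\ref{l:regular}, it follows that $\RG_c(F^\circ,\Ql)$ is an iterated extension of $\RG_c(F^\circ,\cK)$ and negligible complexes.

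Let $\mathcal L$ be the direct image of $\Ql$ under the finite map $\{(g,\tau):g(\tau)=0\}\to F$. The stalk of $\mathcal L$ has a basis indexed by the base points. Taking the exterior product with the sum of the basis vectors gives a resolution
$$
\Ql\to\mathcal L\to\textstyle\bigwedge^2\mathcal L\to\cdots
$$
of the extension by zero of $\Ql$ from $F^\circ$. We tensor it with $\cK$. The part in degrees at least $s$ is quasi-isomorphic to a sheaf in degree $s$, supported on solutions with at least $s$ base points. Its contribution lies in degrees at most $D+(\iota d-2s)+s$, and so is negligible. Note that this uses $\iota\geq3$.

For $r<s$, the $r$th term contributes $\RG_c(\Conf_r\mathcal C,P_r)[-r]$. Here $\Conf_r\mathcal C$ is the space of reduced divisors of degree $r$ on $\mathcal C$, and $P_r$ is a mixed complex whose stalk at $Q$ is
$$
\RG_c(F_Q,\cK)=\RG_{F_Q}(F,\Ql)^\vee[-2D](-D),
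$$
twisted by the sign character, where $F_Q=\{g\in F:g|_Q=0\}$.

\begin{lemma}\label{l:vertex}
Evaluation on $Q$ induces an isomorphism
$$
H^i_{\{0\}}(Y^Q,\Ql)\cong H^i_{F_Q}(F,\Ql)\qquad\text{for }i\leq4s .
$$
For every $i$ the left side has weights at least $i-r$.
\end{lemma}

\begin{proof}
For $Q'\subset Q$, apply Theorem~\ref{t:coh} to the constant sheaf on $\{j\}\times(Y^\circ)^{Q'}$. Since $Y$ is a cone, this shows that evaluation is $(4s+1)$-connected on cohomology over the open set of $Y^Q$ where the coordinates in $Q'$ are non-zero. The first claim follows by Mayer--Vietoris. The second follows from the K\"unneth formula, since $H^i_{\{0\}}(Y)$ is the reduced cohomology of the smooth variety $Y^\circ$ in degree $i-1$.
\end{proof}

Let $M_r=\RG_c(\Conf_r\mathcal C,\tau_{\geq2D-4s}P_r)[-r]$. The other truncation of $P_r$ contributes in degrees below $2D-4s+3r$, which is negligible. So $\RG_c(F^\circ,\Ql)$ is an iterated extension of negligible complexes and of $M_0,\dots,M_{s-1}$. By Lemma~\ref{l:vertex} and \cite{Del}, the group $H^i(M_r)$ has weights at most $i$.

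We have no control on the weights of the negligible complexes, and we deal with this as follows. Pass to the generalised eigenspaces of Frobenius of weight greater than $w+1$, which is an exact operation. The negligible complexes then lie in degrees at most $w$, and the $M_r$ in degrees at least $w+2$. So every iterated extension of them vanishes in degree $w+1$, and the Euler characteristic of the part in degrees at least $w+2$ is additive. By \cite{Del}, these eigenspaces of $\RG_c(F^\circ,\Ql)$ lie entirely in degrees at least $w+2$. The trace formula therefore gives
$$
\#F^\circ(\FF_{q^a})=\sum_{r<s}\operatorname{tr}(\operatorname{Frob}^a\mid M_r)+O(q^{a(w+1)/2}),
$$
with an implied constant independent of $a\geq1$.

By Poincar\'e duality on $Y^\circ$, the trace of Frobenius at $\fp$ on $\RG_{\{0\}}(Y,\Ql)^\vee$ is $1-\sigma_\fp$. The shift by $r$ and the sign character together contribute $-1$ for each closed point of $Q$. Define $E_r(a)$ by
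$$
\sum_{r\geq0}E_r(a)u^r=\prod_{\fp}\big(1+(\sigma_\fp-1)u^{\deg\fp}\big),
$$
the product being over the closed points of $\mathcal C_{\FF_{q^a}}$. By Lemma~\ref{l:vertex}, restoring the groups $H^i_{\{0\}}(Y^Q)$ with $i>4s$ changes the trace at each of the $O(q^{as})$ points $Q$ by $O(q^{a(D-3s/2)})$. Since $(w+1)/2\leq D-s/4$, we conclude that
\begin{equation}\label{eq:powersum}
\#F^\circ(\FF_{q^a})-q^{aD}\sum_{r<s}E_r(a)=O(q^{a(D-s/4)}).
\end{equation}

It remains to control the implied constant. Define the norm of a power sum $a\mapsto\sum c_\alpha\alpha^a$ to be $\sum|c_\alpha|$. It is submultiplicative, and it does not increase when $a$ is replaced by a multiple of $a$. We claim that the left side of \eqref{eq:powersum} is a power sum of norm at most $C_1^d$, for a constant $C_1$.

By \cite[Theorem 12]{Katz}, a subscheme of $\AA^N$ defined by $N'$ equations of bounded degree has total compactly supported Betti number $e^{O(N+N')}$. Over $\overline\FF_q$, the scheme
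$$
\Big\{(g,h):\ g\in F,\ \deg h_i<d,\ \sum_ih_ig_i=1\Big\}
$$
is of this form with $N+N'=O(d)$, and it is an affine space bundle over $F^\circ$. This deals with the first term. Next, $q^{-a\nu}\#Y^\circ(\FF_{q^a})-1$ has norm at most a constant $b\geq1$. By M\"obius inversion, the number of closed points of degree $i$ on $\mathcal C_{\FF_{q^a}}$ has norm at most $m+2$. On taking logarithms, the norm of $E_r$ is at most the coefficient of $u^r$ in $\prod_{i\geq1}(1-bu^i)^{-m-2}$. Setting $u=1/(4b)$ shows that this is $e^{O(r+m)}$, and the claim follows.

By \eqref{eq:powersum}, every $\alpha$ occurring in this power sum has $|\alpha|\leq q^{D-s/4}$. So its value at $a=1$ is at most $C_1^dq^{D-s/4}$ in absolute value. By \eqref{eq:sigma} we have $\sum_{r\geq s}|E_r(1)|\ll q^{-s/4}$ for large $q$. Hence
$$
\#F^\circ(\FF_q)=q^D\Big(\prod_{\fp\notin B}\sigma_\fp+O(C_1^dq^{-s/4})\Big).
$$
Since $s\geq d/(2A')$, Proposition~\ref{p:count} follows on taking $q_0$ large.

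\section{Non-free curves: characteristic zero}\label{s:zero}

We now turn to Proposition~\ref{p:free}. In this section the ground field is $\CC$. The starting point is a bound for Fujita invariants.

\begin{lemma}\label{l:mmp}
Let $V$ be a smooth projective variety of positive dimension, and let $\pi:V\to X$ be generically finite onto its image. Let $H=\pi^*\cO(1)$, let $D$ be a reduced divisor with simple normal crossings, and put $E=K_V+D+\iota H$. If there is a non-zero map $\pi^*\hT\to\cO(E)$, then $E-H$ is pseudo-effective.
\end{lemma}

\begin{proof}
Suppose not, and choose an ample $\QQ$-divisor $A$ such that $E-H+A$ is not pseudo-effective. There is a klt pair $(V,\Theta)$ with
$$
\Theta=\Theta_0+\frac{\iota-1}{N}\sum_{i=1}^NH_i,\qquad 0\leq\Theta_0\sim_\QQ D+A,
$$
where $N$ is large and the $H_i$ are pullbacks of general hyperplanes. We have $K_V+\Theta\sim_\QQ E-H+A$. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program gives a birational contraction $V\dashrightarrow V'$ to a Mori fibre space, with $(V',\Theta')$ klt and $\QQ$-factorial. Primes will denote pushforwards. The relative Picard number is one, so the big divisors $H'$ and $A'$ are relatively ample. As $-(K_{V'}+\Theta')$ is relatively ample, so is $H'-E'$.

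The fibres have dimension at least $2$. Indeed, a general fibre $\Phi$ of dimension one would satisfy
$$
2=-K_{V'}\cdot\Phi>\Theta'\cdot\Phi\geq(\iota-1)H'\cdot\Phi\geq2 .
$$
Moreover $\bigcap H_i'$ has codimension at least $3$. For in codimension two $V'$ has quotient singularities \cite[Proposition 4.18]{KM}, and on a smooth surface a klt boundary has multiplicity less than $2\leq\iota-1$. Outside $\bigcap H_i'$, the rational map $V'\dashrightarrow X$ is a morphism and pulls $\cO(1)$ back to $\cO(H')$.

Let $S$ be a general complete intersection surface in a general fibre. It is klt and avoids $\bigcap H'_i$. The map $V'\dashrightarrow V$ is a local isomorphism at all but finitely many points of $S$. So the hypothesis gives a non-zero section of the reflexive sheaf $\hT^\vee\otimes\cO_S(E')$. On the other hand, \eqref{eq:T} gives an exact sequence
$$
0\to\bigoplus_i\cO_S(E'-k_iH')\to\cO_S(E'-H')^n\to\hT^\vee\otimes\cO_S(E')\to0 .
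$$
The middle term has no sections, since $H'-E'$ is ample on $S$. The first term has no $H^1$, by Kawamata--Viehweg vanishing for ample $\QQ$-Cartier Weil divisors \cite[Theorem 2.70]{KM}. This is a contradiction.
\end{proof}

The subvarieties of $X$ fall into countably many families over smooth bases, each admitting a simultaneous resolution $\mathcal V$. Let $\Xi\subset X$ be the union of the closures of the sets of critical values of the maps $\mathcal V\to X$. This includes the whole image when the map is not dominant. It is a countable union of proper closed subsets. We enlarge it so that every rational curve not contained in $\Xi$ is free \cite[II.3.11]{Kol}.

\begin{lemma}\label{l:sub}
Let $W\subsetneq Y$ be an irreducible closed subvariety containing a point over $X-\Xi$. For general $v\in W$, the polynomial maps $w:\AA^1\to W$ of degree at most $e$ with $w(0)=v$ form a set of dimension at most $(\iota-1)e+1$.
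\end{lemma}

\begin{proof}
We first construct a pair $(V,D)$ to which Lemma~\ref{l:mmp} applies.

Suppose that $W$ does not dominate $X$. We may replace $W$ by the cone over its image, and we may assume that this is not a line, as that case is trivial. Let $V$ be the resolution of the image, regarded as a fibre of some $\mathcal V$, and let $D=0$. The map $T_{\mathcal V}|_V\to\pi^*T_X$ is generically surjective. So there is a subbundle $T'\subset T_{\mathcal V}|_V$, containing $T_V$ with non-zero trivial quotient, such that $T'\to\pi^*T_X$ is generically an isomorphism. Its determinant is a section of $\cO(E)$. Its adjugate gives a non-zero map $\pi^*T_X\to T'(E)\to\cO(E)$, which we compose with the surjection $\hT\to T_X$.

Suppose instead that $W$ dominates $X$, so that $\dim W=\dim X$. Let $V$ be a resolution of the closure of $W$ in $\PP^n$ which maps to $X$, and on which the reduced preimage $D$ of the origin and the hyperplane at infinity is a simple normal crossings divisor. The map $V\dashrightarrow Y^\circ$ is a rational section of the $\Gm$-torsor $\pi^*Y^\circ$, with zeros and poles along $D$. Its derivative and the Euler vector field give a generic isomorphism $T_V(-\log D)\oplus\cO\to\pi^*\hT$. The adjugate again gives a non-zero map $\pi^*\hT\to\cO(E)$.

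In both cases $K_V+D+(\iota-1)H$ is pseudo-effective. If $w(0)$ is general, then $w$ lifts to a curve $\varphi:\PP^1\to V$. Write $w=\Gamma w'$ with $w'$ primitive of degree $e'=H\cdot\varphi$. In the first case $w$ is determined by $\varphi$ and by at most $e-e'+1$ coefficients of $\Gamma$. In the second case it is determined by $\varphi$, and $\varphi^{-1}(D)$ has at most $e-e'+1$ points, namely $\infty$ and the roots of $\Gamma$.

Stratify the set of all such $w$ into finitely many smooth irreducible families on which $e'$ and the orders of contact with the components of $D$ are constant. Only families that dominate $W$ under $w\mapsto w(0)$ matter. A first order deformation of $\varphi$ in such a family becomes tangent to $D$ after a local reparametrisation. It is therefore a section of
$$
\mathcal S=\varphi^*T_V(-\log D)+d\varphi(T_{\PP^1})\subset\varphi^*T_V .
$$
For general $\varphi$, dominance implies that $\mathcal S$ is generically generated by its sections, and that $\varphi$ has non-negative degree on pseudo-effective divisors. Hence
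$$
h^0(\mathcal S)=\deg\mathcal S+\dim V\leq(\iota-1)e'+\#\varphi^{-1}(D)+\dim V .
$$
In either case the family has dimension at most $(\iota-1)e'+(e-e'+1)+\dim W$. The lemma follows on passing to a general fibre over $W$.
\end{proof}

We shall twice use the following remark. Let $\Gm$ act linearly on an affine space with non-negative weights, and let $\cF$ be an irreducible locally closed subset. The closure of $\{(z,z\cdot g):z\neq0,\ g\in\cF\}$ is irreducible of dimension $\dim\cF+1$, and it meets $z=0$. So its fibre over $z=0$ has dimension $\dim\cF$. We call this fibre the \emph{limit} of $\cF$.

\begin{lemma}\label{l:zero}
Let $v\in Y^\circ$ lie over $X-\Xi$. The primitive solutions $w$ of degree $e$ with $w(0)=v$ form a set of dimension at most $\iota e$. Those which are not $\mu$-free form a set of dimension at most $(\iota-1)e+n(\mu+1)$.
\end{lemma}

\begin{proof}
The first statement holds because these curves are free. Let $\cF$ be an irreducible component of the second set. Fixing the values at $\mu$ distinct points, we find an irreducible subfamily $\cF'$ with $\dim\cF'\geq\dim\cF-\nu\mu$. Its tangent space at any $w$ lies in $H^0(w^*\hT(-\mu))$, which generates no fibre of this bundle. By generic smoothness, evaluation at any $\tau\in\AA^1$ fails to map $\cF'$ dominantly to $Y$.

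Let $\mathcal W\subset\AA^1\times Y$ be the closure of the union of the graphs of the members of $\cF'$. For very general $\tau$, its fibre $W$ over $\tau$ is the closure of $\{w(\tau):w\in\cF'\}$, and it satisfies the hypotheses of Lemma~\ref{l:sub}. For general $v'\in W$, the condition $w(\tau)=v'$ cuts out a family with a component $\cF''$ of dimension at least $\dim\cF'-\nu$. The limit of $\cF''$ under $w\mapsto w(\tau+zt)$ consists of polynomial maps to $W$ of degree at most $e$, with value $v'$ at $0$. Hence $\dim\cF''\leq(\iota-1)e+1$, and the lemma follows.
\end{proof}

\section{Non-free curves: large characteristic}\label{s:large}

Spreading out Lemma~\ref{l:zero} gives information in characteristic $p$ only for degrees bounded in terms of $p$. We shall see that one suitably chosen degree is enough. Put
$$
m=16n^4,\qquad e=4nm,\qquad a=e-m .
$$
For a non-zero solution $w$, let $\syz(w,N)$ be the dimension of the space of $h\in K[t]^n$ with $\deg h<N$ and $\partial f(w)h=0$. Suppose that the primitive part $w'$ of $w$ has degree $e'$, and write $w'^*\hT=\bigoplus\cO(e'-b_i)$. Then $b_i\geq0$ and $\sum b_i=(\kappa-R)e'$. Writing $x_+=\max\{x,0\}$, we have
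\begin{equation}\label{eq:syz}
\syz(w,N)=\sum_i(N-b_i)_+=\nu N-(\kappa-R)e'+\sum_i(b_i-N)_+ .
\end{equation}
If $\deg w\leq e$ we define
$$
\eta(w)=\syz(w,a)-\nu a+(\kappa-R)e=(\kappa-R)(e-e')+\sum_i(b_i-a)_+ .
$$
This function is upper semicontinuous, and $0\leq\eta(w)\leq ne$.

Call $v\in Y^\circ$ \emph{good} if the solutions of degree at most $e$ with $w(0)=v$ have dimension at most $\iota e$, and those with $\eta(w)\geq m/2$ have dimension at most $\iota e-m/n$.

\begin{lemma}\label{l:good}
There is a constant $p_0$ such that, if $K$ has characteristic $0$ or at least $p_0$, then all points over some dense open set $U_0\subset X$ are good.
\end{lemma}

\begin{proof}
First let $K=\CC$, and let $v$ lie over $X-\Xi$. Write $w=\Gamma w'$ with $\Gamma(0)=1$. By Lemma~\ref{l:zero}, the solutions with $\deg w'=e'$ have dimension at most
$$
(e-e')+\iota e'\leq\iota e-2(e-e').
$$
If $\eta(w)\geq m/2$, then either $2(e-e')\geq m/n$ or some $b_i$ exceeds $a$. In the second case $w'$ is not $m$-free, and Lemma~\ref{l:zero} bounds the dimension by $(\iota-1)e+n(m+1)\leq\iota e-m/n$. So $v$ is good.

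Smooth complete intersections of the given degrees are parametrised by a scheme of finite type over $\ZZ$. Since $e$ is fixed, the good points form a constructible subset of the universal cone. The set of parameters over which this subset is not dense is constructible, and we have just shown that it has no point of characteristic zero. It therefore lies over finitely many primes. Finally, the good set is invariant under scalars, and there are finitely many multidegrees for each $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:free}]
We may assume that $d\geq1$. Let $\cF$ be an irreducible family of primitive solutions of degree $d$ which meet $U_0$ and are not $\mu$-free. Put $r=\lceil d/e\rceil$. Choose a member of $\cF$, and distinct points $\tau_1,\dots,\tau_r$ at which it takes values $v_1,\dots,v_r$ over $U_0$. Fixing these values gives an irreducible subfamily $\cF'$ with $\dim\cF'\geq\dim\cF-\nu r$.

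Let $Q=\prod(t-\tau_j)$, and consider the rings
$$
\mathcal R_z=K[t,u]/(Q(t)-zu),\qquad z\in K .
$$
They have the common basis $t^iu^l$ with $i<r$, and their structure constants are polynomials in $z$. For $z\neq0$ we have $\mathcal R_z=K[t]$, and the basis elements with $l<N$ span the polynomials of degree less than $rN$. For $z=0$ we have $\mathcal R_0=K[u]^r$.

Expand $g\in\cF'$ as $\sum_{l\leq e}g_lQ^l$ with $\deg g_l<r$. In $\mathcal R_z$ it equals $\sum z^lg_lu^l$. The limit of $\cF'$ as $z\to0$ therefore consists of tuples $(w_1,\dots,w_r)$, where $w_j\in K[u]^n$ is a solution of degree at most $e$ with $w_j(0)=v_j$.

Consider the kernel of $h\mapsto\partial f(g)h$ on vectors spanned by the basis elements with $l<a$. Its dimension is upper semicontinuous in $(z,g)$. For $z\neq0$ it is $\syz(g,ra)$. As $g$ is not $\mu$-free, one of its $b_i$ exceeds $d-\mu$. So \eqref{eq:syz} shows that every point of the limit satisfies
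$$
\sum_j\syz(w_j,a)\geq\nu ra-(\kappa-R)d+(d-\mu-ra).
$$
Since $re-e<d\leq re$, this gives
$$
\sum_j\eta(w_j)\geq rm-e-\mu .
$$
Hence $\eta(w_j)\geq m/2$ for at least $(rm/2-e-\mu)/(ne)$ indices $j$. All the $v_j$ are good, so the limit has dimension at most
$$
\iota er-\frac mn\cdot\frac{rm/2-e-\mu}{ne}\leq\iota er-2nr+e+\mu .
$$
It follows that
$$
\dim\cF\leq\iota er-r+e+\mu\leq\Big(\iota-\frac1e\Big)d+\mu+(\iota+1)e .
$$
This proves the proposition with $\delta_0=1/e$, and completes the proofs of Theorems~\ref{t:main} and~\ref{t:coh}.
\end{proof}

\end{document}
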